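\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{assumption}[lemma]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cJ}{\mathcal J}
\newcommand{\sL}{\mathsf L}
\newcommand{\sK}{\mathsf K}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\eqref}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[The oscillation theorem for the fractional Laplacian]{Hankel forms and the oscillation theorem for the fractional Laplacian}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Fractional Laplacian, zeros of eigenfunctions, quasi-Carleman operators, the sigma-function, complete Bernstein functions}
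\subjclass[2020]{35R11, 35P05, 47B35}

\begin{abstract}
The fractional Laplacian $(-\Delta)^s$ on an interval is a nonlocal operator, and it has been an open question whether its eigenfunctions obey Sturm's oscillation theorem. We prove that they do: for $0<s\le 2$, the $n$th eigenfunction has exactly $n-1$ zeros, all of them simple. The same is true for the radial factors of eigenfunctions in a ball of any dimension, and for all unbounded complete Bernstein functions of the Laplacian. The proof uses the quasi-diagonalization of the Hankel form that couples the domain to its exterior. We also show that, for $0<s<1$, the ground state is superharmonic in every bounded open set, and that Courant's bound fails in dimensions $d\ge2$.
\end{abstract}

\maketitle

\section{Introduction}

{\bf 1.1.}
The fractional Laplacian in a bounded open set $\Omega\subset\R^d$ is the self-adjoint operator $A(\Omega)$ in $L^2(\Omega)$ generated by the quadratic form
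\begin{equation}\label{form}
\cE[u,u]=\int_{\R^d}\psi(|\xi|^2)\,|\hat u(\xi)|^2\,d\xi,\qquad \psi(z)=z^s,
\end{equation}
on functions that vanish almost everywhere outside $\Omega$. Its spectrum consists of eigenvalues $E_1\le E_2\le\cdots$ tending to infinity. The survey \cite{Fr} describes the spectral theory of this operator.

If $s=1$ and $\Omega$ is an interval, then by Sturm's theorem the $n$th eigenfunction has $n-1$ zeros. For non-integer $s$ the usual proofs break down. There is no Cauchy problem, and the restriction of an eigenfunction to a nodal interval is not an eigenfunction of that interval. The question whether Sturm's count survives goes back to R.~Ba\~nuelos and T.~Kulczycki \cite{BK}. It is listed among the open problems in \cite{Fr}, together with the same question for Courant's bound in dimensions $d\ge2$.

For $s=1/2$ it was shown in \cite{BK} that the $n$th eigenfunction has at most $2n-2$ zeros. The proof counts nodal domains of the harmonic extension. This method was developed for all $s\in(0,1)$ by R.~Frank, E.~Lenzmann and L.~Silvestre \cite{FL,FLS} in the whole space, and by M.~M.~Fall and T.~Weth \cite{FW} in a ball. It shows that the second radial eigenfunction changes sign once. For higher eigenfunctions it loses a factor of two, because a nodal domain of the extension may reach the boundary in several places. More is known about the eigenvalues of an interval: they are simple for $s=1/2$ \cite{KKMS}, for $1/2\le s<1$ \cite{Kw2}, and in fact for all $s\in(0,1)$ \cite{FGMP}. We are not aware of any non-integer $s$ for which the number of zeros was known for all $n$.

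\medskip
{\bf 1.2.}
Our main goal is to find this number. We allow more general functions $\psi$ in \e{form}.

\begin{assumption}\label{As}
One of the following conditions holds.

(a) The function $\psi$ is unbounded and
\begin{equation}\label{psi}
\psi(z)=cz+\int_0^\infty\Big(\frac1{\lambda^2}-\frac1{\lambda^2+z}\Big)d\sigma(\lambda),
\end{equation}
where $c\ge0$ and $\sigma\ne0$ is a nonnegative measure on $(0,\infty)$ for which the integral converges.

(b) $\psi(z)=z^s$ with $1<s\le2$.
\end{assumption}

Up to an additive constant, case (a) covers all unbounded complete Bernstein functions that are not affine. It includes $z^s$ for $0<s<1$, where
\begin{equation}\label{frac}
c=0,\qquad d\sigma(\lambda)=2\pi^{-1}\sin(\pi s)\,\lambda^{2s+1}d\lambda .
\end{equation}
Other examples are $\sqrt{z+1}-1$, $z+z^s$ and $\ln(1+z)$. In all cases $\psi$ increases strictly from $0$ to $\infty$. Hence every eigenvalue can be written as $E=\psi(\mu^2)$ with a unique $\mu>0$.

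\begin{theorem}\label{Int}
Let Assumption~\ref{As} hold, and let $\Omega=(-1,1)$. Then the eigenvalues $E_n=\psi(\mu_n^2)$ are simple. The $n$th eigenfunction is real analytic in $\Omega$, has parity $(-1)^{n-1}$, and has exactly $n-1$ zeros in $\Omega$. All these zeros are simple. Moreover,
\[
\frac{(n-1)\pi}2\le\mu_n<\frac{n\pi}2\ \text{ in case {\rm(a)}},\qquad
\frac{n\pi}2<\mu_n<\frac{(n+1)\pi}2\ \text{ in case {\rm(b)}}.
\]
\end{theorem}

We deduce this from a result on the unit ball $B\subset\R^d$. Put $\nu=d/2-1$. Let $j_{\nu,n}$ be the $n$th positive zero of the Bessel function $J_\nu$, and let $j_{\nu,0}=0$.

\begin{theorem}\label{Ball}
Let Assumption~\ref{As} hold, and let $d\ge1$. Then the eigenvalues $\psi(\mu_n^2)$ of the restriction of $A(B)$ to radial functions are simple. The $n$th radial eigenfunction $u_n(r)$, $r=|x|$, is real analytic in $B$ and $u_n(0)\ne0$. It has exactly $n-1$ zeros in $(0,1)$, and all of them are simple. Moreover,
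\begin{equation}\label{bounds}
j_{\nu+1,n-1}\le\mu_n<j_{\nu,n}\ \text{ in case {\rm(a)}},\qquad
j_{\nu,n}<\mu_n<j_{\nu+1,n}\ \text{ in case {\rm(b)}}.
\end{equation}
\end{theorem}

Theorem~\ref{Ball} applies to all angular momenta. Indeed, let $P$ be a homogeneous harmonic polynomial of degree $\ell$. By Bochner's relation (see \cite[Chapter~IV, \S3]{SW} and \cite{DKK}), the restriction of $A(B)$ to the functions $P(x)v(|x|)$ is unitarily equivalent to the radial problem for $v$ in dimension $d+2\ell$.

\medskip
{\bf 1.3.}
The method comes from the paper \cite{Y} by D.~R.~Yafaev on Hankel operators. Let $d=1$ and $0<s<1$. Between a point $1-t$ of the interval and a point $1+\tau$ of its exterior, the kernel of $(-\Delta)^s$ is a negative multiple of $(t+\tau)^{-1-2s}$. This is the kernel of a quasi-Carleman operator in the terminology of \cite{Y}. Such an operator is represented there, in the sense of forms, as
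\begin{equation}\label{QD}
H=\sL^*\Sigma\,\sL ,
\end{equation}
where $\sL$ is the Laplace transform and $\Sigma$ is multiplication by the so-called sigma-function. In \cite{Y} this identity serves to read off the sign of $(Hf,f)$ from that of the sigma-function.

We use it for two different arguments. If the sigma-function is positive, then $(Hf_1,f_2)$ has a definite sign as soon as $\sL f_1$ and $\sL f_2$ do not change sign, however strongly $f_1$ and $f_2$ oscillate. The main observation is that \emph{the Laplace transform of an eigenfunction never changes sign} (Lemma~\ref{Sign}). We then apply \e{QD} to the multiplier
\begin{equation}\label{psimu}
\psi_\mu(z)=\frac{z-\mu^2}{\psi(z)-\psi(\mu^2)},
\end{equation}
which turns the nonlocal equation into a differential one with a right-hand side of fixed sign. For example, every even eigenfunction of the interval has, up to a sign, the form
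\begin{equation}\label{cos}
a\cos\mu x-\int_0^\infty\frac{\cosh\lambda x}{\lambda^2+\mu^2}\,d\rho(\lambda)
\end{equation}
with a \emph{nonnegative} measure $\rho$. The zeros of such a function can be counted directly.

The closest earlier result is due to M.~Kwa\'snicki \cite{Kw1} (see \cite{KKMS} for $s=1/2$). He showed that the generalized eigenfunctions on the \emph{half-line} are differences of a sine and a completely monotone function. The function \e{psimu} and its Bernstein property are taken from his paper. His proof rests on the explicit Wiener--Hopf solution. Nothing of that kind is available for an interval or a ball, and Lemma~\ref{Sign} takes its place.

The same argument gives a result for arbitrary domains.

\begin{theorem}\label{Sup}
Let $\psi$ satisfy Assumption~\ref{As}{\rm(a)}, and let $\Omega\subset\R^d$ be a bounded open set. If $u\ge0$ is an eigenfunction of $A(\Omega)$ with the eigenvalue $\psi(\mu^2)$, then $-\Delta u\ge\mu^2u$ in $\Omega$ in the sense of distributions. In particular, the ground state is superharmonic, and on an interval it is concave.
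\end{theorem}

For $\psi(z)=z^s$ concavity on an interval was conjectured in \cite{BKM}. Superharmonicity was known for $s=1/2$ \cite{BK}, for $1/s\in\mathbb N$ \cite{BD}, and for balls if $1/2<s<1$ and $d\le11$ \cite{AJ}.

In contrast to the case $s=1$, nothing of the nodal count remains for general domains. Recall that a nodal domain is a connected component of the set $\{x\in\Omega:u(x)\neq0\}$.

\begin{theorem}\label{Cou}
Let $\psi(z)=z^s$, $0<s<1$, and $d\ge2$. For every $m$ there is a bounded connected open set $\Omega\subset\R^d$ such that each real eigenfunction corresponding to $E_2$ has at least $m$ nodal domains.
\end{theorem}

Thus the answer to the question in \cite{Fr} is positive for Sturm's bound and negative for Courant's. We do not treat the orders $s>2$ or operators with a potential.

\medskip
{\bf 1.4.}
The form of identity \e{QD} that we need is derived in Section~2. In Section~3 we prove representation \e{cos}, its analogue for balls, and Theorem~\ref{Sup}. The zeros are counted in Section~4, which contains the proofs of Theorems~\ref{Int} and \ref{Ball}. Theorem~\ref{Cou} is proved in the Appendix.

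Functions on $\R^d$ are taken to be real, $(\cdot,\cdot)$ is the scalar product in $L^2(\R^d)$, and $\hat u$ is the unitary Fourier transform. For $d=1$ ``radial'' means ``even''. We denote by $\cH$ the Hilbert space of functions on $\R^d$ with the norm $(\cE[u,u]+\|u\|^2)^{1/2}$. The form domain $\cH_0(\Omega)$ of $A(\Omega)$ consists of those $u\in\cH$ that vanish almost everywhere outside $\Omega$. For a ball it coincides with the closure of $C_0^\infty(B)$, as one sees by dilation and mollification.

We put $G_\lambda=(-\Delta+\lambda^2)^{-1}$ for $\lambda>0$. This is the convolution with a positive function $g_\lambda(|x|)$, and it is bounded in $\cH$. Finally,
\[
\cJ(r)=\Gamma(\nu+1)(2/r)^\nu J_\nu(r),\qquad \cI(r)=\cJ(ir).
\]
Thus $\cJ(\mu|x|)$ and $\cI(\lambda|x|)$ are the smooth radial solutions of $-\Delta y=\mu^2y$ and $\Delta y=\lambda^2y$ that equal $1$ at the origin. The function $\cI$ is a power series in $r^2$ with positive coefficients. For $d=1$ we have $\cJ=\cos$ and $\cI=\cosh$.

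\section{The sigma-measure and exterior forms}

In this section we show that a function of the Laplacian couples a ball to its exterior through a form of type \e{QD}.

\medskip
{\bf 2.1.}
Consider the functions
\begin{equation}\label{chi}
\chi(z)=c_0+c_1z+\int_0^\infty\Big(\frac1{\lambda^2}-\frac1{\lambda^2+z}\Big)d\sigma_\chi(\lambda),
\end{equation}
where $c_0\in\R$, $c_1\ge0$, and $\sigma_\chi$ is a nonnegative measure on $(0,\infty)$ such that
\begin{equation}\label{int}
\int_0^\infty\lambda^{-2}(1+\lambda^2)^{-1}d\sigma_\chi(\lambda)<\infty .
\end{equation}
We call $\sigma_\chi$ the sigma-measure of $\chi$. We need the following standard criterion \cite[Theorem~6.2]{SSV}. If $\chi$ is analytic in $\mathbb C\setminus(-\infty,0]$, nonnegative on $(0,\infty)$, and $\Im\chi(z)\ge0$ for $\Im z>0$, then $\chi$ has the form \e{chi}.

Put $\varkappa=1$ in case (a) and $\varkappa=-1$ in case (b). In case (a) the next statement is contained in \cite{Kw1}.

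\begin{lemma}\label{Quo}
For every $\mu>0$ the function $\varkappa\psi_\mu$, with $\psi_\mu$ defined by \e{psimu}, has the form \e{chi}. Its sigma-measure $\sigma_\mu$ is not zero.
\end{lemma}

\begin{proof}
Let $w=1/\psi_\mu$. In case (a) formula \e{psi} gives
\[
w(z)=c+\int_0^\infty\frac{d\sigma(\lambda)}{(\lambda^2+\mu^2)(\lambda^2+z)} .
\]
Hence $w>0$ on $(0,\infty)$ and $\Im w<0$ in the upper half-plane. So the criterion applies to $\psi_\mu$.

In case (b) let first $s<2$, and let $\sigma'$ be the sigma-measure of $z^{s-1}$. Multiplying representation \e{psi} of $z^{s-1}$ by $z$, we find that
\[
w(z)=\int_0^\infty\Big(\frac1{\lambda^2}-\frac{\lambda^2}{(\lambda^2+\mu^2)(\lambda^2+z)}\Big)d\sigma'(\lambda).
\]
If $s=2$, then $w(z)=z+\mu^2$. In both cases $\Im w>0$ in the upper half-plane, $w$ increases on $[0,\infty)$, and $w(0)=\mu^{2s-2}$. So the criterion applies to $\mu^{2-2s}-\psi_\mu$.

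If $\sigma_\mu=0$, then $\psi_\mu$ is affine. By \e{psimu}, $\psi$ is then affine or bounded, which is excluded.
\end{proof}

\begin{remark}
For $\psi(z)=z^s$ with $0<s<2$, $s\ne1$, the Stieltjes inversion formula yields
\[
d\sigma_\mu(\lambda)=\frac{2|\sin\pi s|}{\pi}\,\frac{(\lambda^2+\mu^2)\,\lambda^{2s+1}}{|\lambda^{2s}e^{i\pi s}-\mu^{2s}|^2}\,d\lambda .
\]
For $s>2$ the function $\psi_\mu$ has non-real poles, so that Lemma~\ref{Quo} is no longer true.
\end{remark}

\medskip
{\bf 2.2.}
An eigenfunction satisfies its equation only inside $\Omega$. The remainder lives on the complement and may be singular at the boundary. It is therefore convenient to treat it as a functional.

\begin{definition}
A continuous linear functional $f$ on $\cH$ is called exterior to $\Omega$ if $\la f,v\ra=0$ for all $v\in\cH_0(\Omega)$.
\end{definition}

\begin{lemma}\label{Ext}
Let $f$ be exterior to $\Omega$, let $\varphi\in C_0^\infty(\Omega)$, and let $\chi$ be given by \e{chi}. Then
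\begin{equation}\label{ext}
\la f,\chi(-\Delta)\varphi\ra=-\int_0^\infty\la f,G_\lambda\varphi\ra\,d\sigma_\chi(\lambda),
\end{equation}
and the integral converges absolutely.
\end{lemma}

\begin{proof}
For $z\ge0$ we have
\[
0\le\frac1{\lambda^2}-\frac1{\lambda^2+z}\le\frac{1+z}{\lambda^2(1+\lambda^2)} .
\]
Since $\hat\varphi$ decays rapidly, it follows from \e{int} that the integral in
\[
\chi(-\Delta)\varphi=c_0\varphi-c_1\Delta\varphi+\int_0^\infty(\lambda^{-2}\varphi-G_\lambda\varphi)\,d\sigma_\chi(\lambda)
\]
converges absolutely in $\cH$. It remains to apply $f$, which annihilates $\varphi$ and $\Delta\varphi$.
\end{proof}

\medskip
{\bf 2.3.}
Now let $\Omega=B$. For a radial function $\varphi\in\cH_0(B)$, consider its Laplace transform
\[
(\sL\varphi)(\lambda)=\int_B\varphi(x)e^{\lambda x_1}dx=\int_B\varphi(x)\,\cI(\lambda|x|)\,dx,\qquad\lambda>0.
\]

\begin{lemma}\label{Rank}
Let $f$ be exterior to $B$. Then there is a continuous function $\sK f$ on $(0,\infty)$ such that
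\begin{equation}\label{rank}
\la f,G_\lambda\varphi\ra=(\sK f)(\lambda)\,(\sL\varphi)(\lambda)
\end{equation}
for all radial $\varphi\in\cH_0(B)$ and all $\lambda>0$.
\end{lemma}

\begin{proof}
Let $|x|>1$. The function $y\mapsto g_\lambda(|x-y|)$ satisfies the equation $\Delta g=\lambda^2g$ in $B$. Hence its mean over the sphere $|y|=r<1$ equals $g_\lambda(|x|)\,\cI(\lambda r)$. It follows that
\[
(G_\lambda\varphi)(x)=g_\lambda(|x|)\,(\sL\varphi)(\lambda),\qquad|x|>1 .
\]
Fix a radial function $\varphi_0\in C_0^\infty(B)$ with $\varphi_0\ge0$ and $\varphi_0\ne0$. Then $\sL\varphi_0>0$, and
\[
(\sL\varphi_0)(\lambda)\,G_\lambda\varphi-(\sL\varphi)(\lambda)\,G_\lambda\varphi_0\in\cH_0(B).
\]
Applying $f$ to this function, we get \e{rank} with
\[
(\sK f)(\lambda)=\frac{\la f,G_\lambda\varphi_0\ra}{(\sL\varphi_0)(\lambda)} .\qedhere
\]
\end{proof}

Lemmas~\ref{Ext} and \ref{Rank} together give the required identity.

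\begin{theorem}\label{Main}
Let $f$ be exterior to $B$, let $\varphi\in C_0^\infty(B)$ be radial, and let $\chi$ be given by \e{chi}. Then
\begin{equation}\label{main}
\la f,\chi(-\Delta)\varphi\ra=-\int_0^\infty(\sK f)(\lambda)\,(\sL\varphi)(\lambda)\,d\sigma_\chi(\lambda),
\end{equation}
and the integral converges absolutely.
\end{theorem}

If $d=1$ and $f$ is an even function, then $(\sK f)(\lambda)=\lambda^{-1}\int_1^\infty e^{-\lambda x}f(x)dx$. In this case \e{main} is identity \e{QD} for the Hankel operator with the sigma-function $(2\lambda)^{-1}d\sigma_\chi/d\lambda$. For the measure \e{frac} this sigma-function equals $\pi^{-1}\sin(\pi s)\lambda^{2s}$, which corresponds to the quasi-Carleman kernel of Subsection~1.3.

\section{The structure of eigenfunctions}

{\bf 3.1.}
Let $u$ be an eigenfunction of $A(\Omega)$ with the eigenvalue $\psi(\mu^2)$. This means that the functional
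\begin{equation}\label{f}
\la f,v\ra=\cE[u,v]-\psi(\mu^2)(u,v)=\int_{\R^d}\big(\psi(|\xi|^2)-\psi(\mu^2)\big)\hat u\,\overline{\hat v}\,d\xi
\end{equation}
is exterior to $\Omega$. By definition \e{psimu}, we have
\begin{equation}\label{loc}
\big(u,(-\Delta-\mu^2)\varphi\big)=\la f,\psi_\mu(-\Delta)\varphi\ra,\qquad\varphi\in C_0^\infty(\Omega).
\end{equation}

For a ball, the right-hand side is given by Theorem~\ref{Main}, and we need the sign of $\sK f$. To find it we test the equation on a function obtained from $\hat u$ by moving a pair of zeros. This device is familiar from the theory of orthogonal polynomials and Toeplitz matrices (cf.\ \cite{Tr}).

\begin{lemma}\label{Sign}
Let $u$ be a radial eigenfunction of $A(B)$, and let $f$ be defined by \e{f}. Then
\[
(\sK f)(\lambda)\,(\sL u)(\lambda)<0\quad\text{for all }\lambda>0 .
\]
\end{lemma}

\begin{proof}
Put $v=u-(\lambda^2+\mu^2)G_\lambda u$. Since $\la f,u\ra=0$, it follows from \e{rank} that
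\[
\la f,v\ra=-(\lambda^2+\mu^2)\,(\sK f)(\lambda)\,(\sL u)(\lambda).
\]
On the other hand, $\hat v=(|\xi|^2-\mu^2)(|\xi|^2+\lambda^2)^{-1}\hat u$, whence
\[
\la f,v\ra=\int_{\R^d}\frac{\big(\psi(|\xi|^2)-\psi(\mu^2)\big)\big(|\xi|^2-\mu^2\big)}{|\xi|^2+\lambda^2}\,|\hat u(\xi)|^2d\xi .
\]
This integral is positive because $\psi$ is strictly increasing.
\end{proof}

Both factors in Lemma~\ref{Sign} are continuous. Replacing $u$ by $-u$ if necessary, we may therefore assume that
\begin{equation}\label{norm}
(\sL u)(\lambda)>0,\qquad(\sK f)(\lambda)<0\qquad\text{for all }\lambda>0.
\end{equation}

\medskip
{\bf 3.2.}
Define a measure on $(0,\infty)$ by $d\rho=-(\sK f)\,d\sigma_\mu$. According to Lemma~\ref{Quo} and \e{norm}, it is nonnegative and not zero. Combining \e{loc} with Theorem~\ref{Main} for $\chi=\varkappa\psi_\mu$, we obtain
\begin{equation}\label{weak}
\big(\varkappa u,(-\Delta-\mu^2)\varphi\big)=\int_0^\infty(\sL\varphi)(\lambda)\,d\rho(\lambda)
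\end{equation}
for all radial $\varphi\in C_0^\infty(B)$.

If $\varphi\ge0$ is supported in the region $r<|x|<1$, then $(\sL\varphi)(\lambda)\ge\cI(\lambda r)\int\varphi\,dx$. Since the integral in \e{weak} converges, the functions
\begin{equation}\label{FR}
F(r)=\int_0^\infty\cI(\lambda r)\,d\rho(\lambda),\qquad
R(r)=\int_0^\infty\frac{\cI(\lambda r)}{\lambda^2+\mu^2}\,d\rho(\lambda)
\end{equation}
are finite for all $r<1$. They are power series in $r^2$ with positive coefficients. In particular, $F>0$, $R>0$, and both $R$ and $R'$ are strictly increasing on $[0,1)$. We also have
\begin{equation}\label{RF}
(\Delta+\mu^2)R=F\quad\text{in }B.
\end{equation}

Identity \e{weak} says that $(-\Delta-\mu^2)(\varkappa u)=F$ in $B$. Here radial test functions suffice because both sides are radial. By \e{RF}, the function $y=\varkappa u+R$ is a radial solution of the equation $-\Delta y=\mu^2y$ in $B$. Hence $y(r)=a\cJ(\mu r)$ with a constant $a$, and $u$ is real analytic in $B$.

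It remains to describe the behavior of $u$ at the boundary.

\begin{lemma}\label{Bd}
Under normalization \e{norm} there are points $r<1$ arbitrarily close to $1$ where $u(r)>0$.
\end{lemma}

\begin{proof}
Suppose that $u\le0$ on an interval $(r_0,1)$, and choose $r_1\in(r_0,1)$. By analyticity, $u$ does not vanish identically on $(r_1,1)$. We have
\[
(\sL u)(\lambda)\le\cI(\lambda r_0)\int_B|u|\,dx-\cI(\lambda r_1)\int_{r_1<|x|<1}|u|\,dx .
\]
Since $\cI(\lambda r_1)/\cI(\lambda r_0)\to\infty$ as $\lambda\to\infty$, the right-hand side is negative for large $\lambda$. This contradicts \e{norm}.
\end{proof}

In case (a) we have $u=y-R$, and Lemma~\ref{Bd} shows that $R(1-0)\le y(1)$. In case (b) the function $u$ belongs to $H^1(\R^d)$. Being radial, it is continuous for $r>0$, and so $u(r)\to0$ as $r\to1$. Thus $R(1-0)=y(1)$. We have proved the following statement.

\begin{theorem}\label{Rep}
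Let Assumption~\ref{As} hold. Let $u$ be a radial eigenfunction of $A(B)$ with the eigenvalue $\psi(\mu^2)$, normalized by \e{norm}. Then
\begin{equation}\label{rep}
\varkappa u(r)=y(r)-R(r),\qquad y(r)=a\cJ(\mu r),\qquad0\le r<1,
\end{equation}
where $R$ is given by \e{FR} with a nonnegative measure $\rho\ne0$. Moreover,
\begin{equation}\label{end}
0<R(r)<R(1-0)\le y(1),\qquad0\le r<1,
\end{equation}
and $R(1-0)=y(1)$ in case {\rm(b)}. In particular, $J_\nu(\mu)\ne0$.
\end{theorem}

\medskip
{\bf 3.3.}
Let us prove Theorem~\ref{Sup}. Now $\Omega$ is arbitrary and $u\ge0$. Since $g_\lambda$ has integral $\lambda^{-2}$, representation \e{psi} implies that
\[
\cE[v,w]=c\,(\nabla v,\nabla w)+\frac12\iint k(x-y)\big(v(x)-v(y)\big)\big(w(x)-w(y)\big)dx\,dy,
\]
where $k(x)=\int g_\lambda(|x|)\,d\sigma(\lambda)\ge0$. Consequently, the positive and negative parts $h_\pm\ge0$ of a function $h\in\cH$ belong to $\cH$, and
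\begin{equation}\label{Mar}
\cE[h_+,h_-]\le0 .
\end{equation}
In particular, the ground state can be chosen nonnegative.

We first check that $\la f,v\ra\le0$ for every nonnegative $v\in\cH$. For $\varepsilon>0$ put $w=(v-u/\varepsilon)_+$. Then $v-w=\min\{v,u/\varepsilon\}$ belongs to $\cH_0(\Omega)$, so that $\la f,v\ra=\la f,w\ra$. Applying \e{Mar} to $h=v-u/\varepsilon$, we find that $\cE[h,w]\ge\cE[w,w]$. Therefore
\[
\la f,v\ra\le\cE[u,w]\le\varepsilon\big(\cE[v,w]-\cE[w,w]\big)\le\varepsilon\,\cE[v,v]/4 ,
\]
and we let $\varepsilon\to0$.

Now take $\varphi\in C_0^\infty(\Omega)$ with $\varphi\ge0$. Then $G_\lambda\varphi\ge0$. It follows from \e{loc} and Lemmas~\ref{Quo} and \ref{Ext} that
\[
\big(u,(-\Delta-\mu^2)\varphi\big)=-\int_0^\infty\la f,G_\lambda\varphi\ra\,d\sigma_\mu(\lambda)\ge0 .
\]
This is the assertion of Theorem~\ref{Sup}.

\section{Oscillation theory}

We show that the number of zeros of a function \e{rep} is determined by $\mu$, and we locate $\mu_n$ among the zeros of Bessel functions. We use their interlacing
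\begin{equation}\label{inter}
j_{\nu,n}<j_{\nu+1,n}<j_{\nu,n+1},\qquad n\ge1,
\end{equation}
and the fact that the numbers $j_{\nu+1,n}$ are the positive critical points of $\cJ$ (see \cite{Wa}).

\medskip
{\bf 4.1.}
Let $\Delta_D$ and $\Delta_N$ be the Dirichlet and Neumann Laplacians in $B$. The $n$th radial eigenvalues of $-\Delta_D$ and $-\Delta_N$ are $j_{\nu,n}^2$ and $j_{\nu+1,n-1}^2$, respectively. Comparisons of the following kind are known; see \cite{CS} for the Dirichlet case and \cite{Na} for the Neumann case. We give a proof for completeness.

\begin{lemma}\label{Br}
Let $\psi(\mu_n^2)$ be the radial eigenvalues of $A(B)$, counted with multiplicity. Then
\[
j_{\nu+1,n-1}\le\mu_n\le j_{\nu,n}\ \text{ in case {\rm(a)}},\qquad
j_{\nu,n}\le\mu_n\le j_{\nu,n+1}\ \text{ in case {\rm(b)}}.
\]
If $d=1$, then in case {\rm(a)} the $n$th eigenvalue on odd functions is at least $\psi\big((n-1/2)^2\pi^2\big)$.
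\end{lemma}

\begin{proof}
In case (a), let $u\in L^2(B)$ be extended by zero. The quantities
\[
\big((\lambda^2-\Delta_D)^{-1}u,u\big),\qquad(G_\lambda u,u),\qquad\big((\lambda^2-\Delta_N)^{-1}u,u\big)
\]
are the suprema of $2(u,v)-\|\nabla v\|^2-\lambda^2\|v\|^2$ over $H_0^1(B)$, $H^1(\R^d)$ and $H^1(B)$, respectively. Extension by zero and restriction to $B$ show that they are listed in nondecreasing order. We substitute this into \e{psi}, and treat the linear term as the monotone limit of $\lambda^4\big(\lambda^{-2}-(\lambda^2+z)^{-1}\big)$ as $\lambda\to\infty$. This gives the inequalities
\[
\|\psi(-\Delta_N)^{1/2}u\|^2\le\cE[u,u]\le\|\psi(-\Delta_D)^{1/2}u\|^2,
\]
where the value $+\infty$ is allowed. It remains to apply the min-max principle to radial functions or, for $d=1$, to odd functions.

In case (b), let $\|u\|=1$. By H\"older's inequality,
\[
\|\nabla u\|^{2s}\le\cE[u,u]\le\|\Delta u\|^s ,
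\]
where the norms are taken over $\R^d$. Since $\cH_0(B)\subset H_0^1(B)$, the first inequality gives $\mu_n\ge j_{\nu,n}$. For the upper bound, consider linear combinations $u$ of the first $n+1$ radial eigenfunctions of $-\Delta_D$ such that $u'(1)=0$. They form a space of dimension at least $n$. Extended by zero, they belong to $H^2(\R^d)$ and satisfy $\|\Delta u\|\le j_{\nu,n+1}^2\|u\|$. Hence $\mu_n\le j_{\nu,n+1}$.
\end{proof}

\medskip
{\bf 4.2.}
We now count the zeros.

\begin{lemma}\label{Cnt}
Let $u$ be as in Theorem~\ref{Rep}, and let $m$ be the number of zeros of $J_\nu$ in $(0,\mu)$. Then $u(0)\ne0$, and all zeros of $u$ in $(0,1)$ are simple. Their number is $m$ in case {\rm(a)} and $m-1$ in case {\rm(b)}. In case {\rm(b)} we also have $\cJ(\mu)\cJ'(\mu)>0$.
\end{lemma}

\begin{proof}
The function $y$ has $m$ zeros $r_1<\dots<r_m$ in $(0,1)$ and changes sign at each of them. By \e{rep}, $u$ does not vanish where $y\le0$. So it suffices to consider the connected components $\Lambda$ of the set $\{r\in[0,1):y(r)>0\}$. Each point $r_k$ is an endpoint of exactly one such component. Since $y(1)>0$, one of the components is adjacent to $1$; we call it the last one.

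On $\Lambda$ put $q=R/y$, so that $\varkappa u=y(1-q)$. Clearly, $q\to+\infty$ at every endpoint of $\Lambda$ that is a zero of $y$. Consider the Wronskian
\[
W=r^{d-1}y^2q'=r^{d-1}(R'y-Ry').
\]
According to \e{RF},
\[
W'=r^{d-1}\big(y\,\Delta R-R\,\Delta y\big)=r^{d-1}yF>0,\qquad r\in\Lambda,\ r>0.
\]
Thus $q$ has at most one critical point in $\Lambda$. It decreases strictly before this point and increases strictly after it. If $0\in\Lambda$, then $W(0)=0$, and $q$ increases on all of $\Lambda$.

\smallskip
$1^0$ Suppose that $\Lambda$ is not the last component. Then $y$ attains its maximum over $\Lambda$ at a point $r_*$ where $y'(r_*)=0$; possibly $r_*=0$. The equation for $y$ implies that
\[
\big(y^2+\mu^{-2}y'^2\big)'=-2\mu^{-2}(d-1)r^{-1}y'^2\le0 .
\]
Hence $y(r_*)\ge y(1)$. By \e{end}, $y(1)>R(r_*)$, and so $q(r_*)<1$. It follows that the equation $q=1$ has exactly two solutions in $\Lambda$ if $\Lambda=(r_k,r_{k+1})$. If $\Lambda=[0,r_1)$, it has exactly one solution, and this solution is positive. The solutions are simple because $q<1$ at the only critical point of $q$.

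\smallskip
$2^0$ Let $\Lambda$ be the last component in case (a). By Lemma~\ref{Bd}, we have $q<1$ at points arbitrarily close to $1$. In view of the shape of $q$, the set $\{q<1\}$ is an interval adjacent to $1$, and $q\le1$ only on the closure of this interval. If $m=0$, then $q$ is increasing, and so $u$ has no zeros. If $m\ge1$, then $q(r_m+0)=+\infty$, and $u$ has exactly one zero in $\Lambda$. It is simple for the same reason as above.

\smallskip
$3^0$ Let $\Lambda$ be the last component in case (b). Now $q(1-0)=1$, and by Lemma~\ref{Bd} we have $q>1$ at points arbitrarily close to $1$. If $W\ge0$ at some point of $\Lambda$, then to the right of it $q$ increases strictly to $1$, which is impossible. Therefore $W<0$ on $\Lambda$. Consequently $m\ge1$, the function $q$ decreases to $1$, and $u$ has no zeros in $\Lambda$. The inequality $W<0$ means that $Ry'>R'y$. Letting $r\to1$ and recalling that $R'$ is increasing, we find that $y'(1)>0$. Together with $y(1)>0$ this gives $\cJ(\mu)\cJ'(\mu)>0$.

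\smallskip
Thus every component contains as many zeros of $u$ as it has endpoints among $r_1,\dots,r_m$. The only exception is the last component in case (b), which has one such endpoint and contains no zeros.
\end{proof}

\medskip
{\bf 4.3.}
We can now prove Theorem~\ref{Ball}. By Theorem~\ref{Rep}, none of the numbers $\mu_n$ is a zero of $J_\nu$.

In case (a), Lemma~\ref{Br} therefore gives $j_{\nu+1,n-1}\le\mu_n<j_{\nu,n}$. By \e{inter}, the number $m$ in Lemma~\ref{Cnt} equals $n-1$.

In case (b), Lemma~\ref{Br} gives $j_{\nu,n}<\mu_n<j_{\nu,n+1}$, so that $m=n$. On this interval the inequality $\cJ(\mu)\cJ'(\mu)>0$ holds only for $\mu<j_{\nu+1,n}$.

In both cases we obtain \e{bounds}. The intervals in \e{bounds} are pairwise disjoint, and so the radial eigenvalues are simple. The assertions about zeros follow from Lemma~\ref{Cnt}.

\medskip
{\bf 4.4.}
It remains to prove Theorem~\ref{Int}. The even eigenfunctions of the interval are the radial eigenfunctions for $d=1$. The odd ones have the form $xv(|x|)$, where $v$ is a radial eigenfunction for $d=3$. By Theorem~\ref{Ball}, the $k$th even eigenfunction has $2k-2$ zeros in $(-1,1)$, and the $k$th odd one has $2k-1$ zeros. All these zeros are simple, including the one at the origin, because $v(0)\ne0$.

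Denote the corresponding values of $\mu$ by $\mu_k^{+}$ and $\mu_k^{-}$. We have $j_{-1/2,k}=(k-1/2)\pi$ and $j_{1/2,k}=k\pi$. The number $j_{3/2,k}$ is the $k$th positive root of the equation $\tan x=x$, so that $j_{3/2,k}<(k+1/2)\pi$. In case (a), estimates \e{bounds} and the last assertion of Lemma~\ref{Br} yield
\[
(k-1)\pi\le\mu_k^+<(k-1/2)\pi\le\mu_k^-<k\pi .
\]
In case (b), estimates \e{bounds} yield
\[
(k-1/2)\pi<\mu_k^+<k\pi<\mu_k^-<(k+1/2)\pi .
\]
Hence the even and odd eigenvalues alternate strictly: $\mu_{2k-1}=\mu_k^+$ and $\mu_{2k}=\mu_k^-$. This gives all the assertions of Theorem~\ref{Int}.

\appendix
\section{Courant's bound}

Here we prove Theorem~\ref{Cou}. Now $\psi(z)=z^s$ with $0<s<1$, so that $\cH=H^s(\R^d)$ and $k(x)=C|x|^{-d-2s}$. We attach a thin winding tube to a ball. The sign of an eigenfunction in the tube is then dictated by its values in the ball.

\medskip
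{\bf A.1.}
The ground state of $B$ is simple, and the second eigenspace consists of the multiples of the functions
\begin{equation}\label{sec}
u_0(x)=(x\cdot e)\,v(|x|),\qquad|e|=1,
\end{equation}
where $v>0$ is the first radial eigenfunction in dimension $d+2$. This is known from \cite{DKK,BBDG,FFTW}. It also follows from \e{bounds} and the fact that the first radial eigenvalue increases strictly with the dimension \cite{DKK}. For $|x|>1$ put
\[
g(x)=\int_Bk(x-y)u_0(y)\,dy .
\]
Reflection in the hyperplane $y\cdot e=0$ shows that $g(x)$ has the sign of $x\cdot e$.

Let $e_1,\dots,e_d$ be the standard basis of $\R^d$. Choose a smooth curve $\theta(t)$, $0\le t\le1$, on the unit sphere that passes through $e_1,-e_1,\dots,e_d,-e_d$, in this order, $m$ times for $t>0$. Put $\gamma(t)=(1+t)\theta(t)$ and
\[
\Omega_\varepsilon=B\cup\{x:\operatorname{dist}(x,\gamma)<\varepsilon\}.
\]
This set is bounded, open and connected.

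Suppose that, for a sequence $\varepsilon\to0$, there are normalized second eigenfunctions $u_\varepsilon$ of $A(\Omega_\varepsilon)$ with fewer than $m$ nodal domains. Since $B\subset\Omega_\varepsilon$, their eigenvalues $E_\varepsilon$ do not exceed $E_2(B)$. Along a subsequence, $u_\varepsilon$ converges weakly in $H^s$ and strongly in $L^2$. The limit vanishes almost everywhere outside $B$, and so it is an eigenfunction of $A(B)$ with an eigenvalue at most $E_2(B)$. In the same way the ground states of $\Omega_\varepsilon$ converge to the ground state of $B$, to which the limit of $u_\varepsilon$ is therefore orthogonal. Thus $u_\varepsilon\to u_0$, where $u_0$ is a function \e{sec} with $v$ suitably normalized.

\begin{lemma}\label{Tube}
Let $|p|>1$ and $g(p)\ne0$. Then there is $r>0$ such that, for all small $\varepsilon$ in the subsequence, $u_\varepsilon g(p)>0$ on $\Omega_\varepsilon\cap B(p,r)$.
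\end{lemma}

\begin{proof}
We may assume that $g(p)>0$. Choose $r$ so that the ball $B(p,3r)$ is at a positive distance from $B$ and $g\ge3c_0>0$ on it.

Let $P_t$ be the kernel of the semigroup $e^{-t(-\Delta)^s}$ on $\R^d$. This semigroup dominates $e^{-tA(\Omega_\varepsilon)}$, whence $|u_\varepsilon|\le e^{tE_2(B)}P_t*|u_\varepsilon|$. For fixed $t$ we have $P_t*|u_\varepsilon|\to P_t*|u_0|$ uniformly, because $P_t\in L^2$. Since $P_t(x)\le Ct|x|^{-d-2s}$, the limit is $O(t)$ on $B(p,3r)$. Letting $t\to0$, we see that
\[
\delta_\varepsilon:=\sup_{B(p,3r)}|u_\varepsilon|\to0 .
\]

Choose functions $\zeta,\eta\in C_0^\infty(\R^d)$ with values in $[0,1]$ as follows. The function $\zeta$ is supported in $B(p,3r)$ and equals $1$ on $B(p,5r/2)$. The function $\eta$ vanishes on $B(p,r)$ and equals $1$ on $B(p,3r)\setminus B(p,2r)$. Put
\[
w=\zeta u_\varepsilon+\delta_\varepsilon\eta,\qquad D=\Omega_\varepsilon\cap B(p,2r).
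\]
Then $w\ge0$ outside $D$. In $D$ we have, weakly on $\cH_0(D)$,
\[
(-\Delta)^sw(x)=E_\varepsilon u_\varepsilon(x)+\int k(x-y)\big(1-\zeta(y)\big)u_\varepsilon(y)\,dy+\delta_\varepsilon(-\Delta)^s\eta(x).
\]
The right-hand side differs from $g(x)$ by a quantity that tends to zero uniformly in $D$. Hence it is at least $c_0$ for small $\varepsilon$.

Testing this equation on $w_-\in\cH_0(D)$ and using \e{Mar}, we get $c_0\int w_-\,dx\le\cE[w,w_-]\le0$. Thus $w\ge0$ everywhere. The function $w$ is smooth in $D$ by interior regularity. At a zero of $w$ in $D$ we would have $(-\Delta)^sw\le0$, which is impossible. So $w>0$ in $D$. It remains to note that $w=u_\varepsilon$ on $B(p,r)$.
\end{proof}

\medskip
{\bf A.2.}
We have $e\cdot e_j\ne0$ for some $j$. By the choice of $\theta$, there are points $p_i=\gamma(t_i)$ with $0<t_1<\dots<t_m$ at which the values $g(p_i)$ are nonzero and alternate in sign. The intersection of $\Omega_\varepsilon$ with the sphere $|x|=|p_i|$ lies within a distance $O(\varepsilon)$ of $p_i$. By Lemma~\ref{Tube}, for small $\varepsilon$ the function $u_\varepsilon$ has the sign of $g(p_i)$ on the whole of this intersection.

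If $i<l$, then a connected subset of $\Omega_\varepsilon$ containing $p_i$ and $p_l$ meets the sphere $|x|=|p_{i+1}|$. There the sign of $u_\varepsilon$ is opposite to that of $u_\varepsilon(p_i)$. Hence the points $p_1,\dots,p_m$ lie in $m$ different nodal domains. This contradicts the choice of $u_\varepsilon$, and Theorem~\ref{Cou} holds with $\Omega=\Omega_\varepsilon$ for all small $\varepsilon$.

\end{document}
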